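\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title[Rigidity of Lagrangian translating solutions]
{Rigidity of Lagrangian translating solutions to the mean curvature flow in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that (a) a connected Lagrangian translator in $\C^2$ with entropy less than three is a plane, a grim reaper cylinder, or one of the translators of Joyce, Lee and Tsui; and (b) a connected, exact, almost calibrated ancient Lagrangian mean curvature flow in $\C^2$ with entropy less than three is a plane, a special Lagrangian conic, or a Joyce--Lee--Tsui translator. Statement (b) completes the classification begun by Lambert--Lotay--Schulze and Lotay--Schulze--Sz\'ekelyhidi.
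\end{abstract}

\maketitle

\section{Introduction}

A singularity of the mean curvature flow is studied by magnifying it, and the simplest limits are solutions that move by similarities. In the Lagrangian setting the shrinking ones are scarce. Chau, Chen and Yuan \cite{CCY} proved that entire self-shrinking Lagrangian graphs are flat, and Neves \cite{N} proved that the tangent flows of a zero-Maslov flow with bounded Lagrangian angle are unions of special Lagrangian cones. Singularities of such flows are therefore of type II, and the smooth self-similar models that remain are special Lagrangians and translators. This paper determines the translators in $\C^2$ that can occur at a singular point of density less than three.

Let $z_j=x_j+iy_j$ be the coordinates of $\C^2$. After a unitary transformation and a dilation, a Lagrangian translator is a Lagrangian surface $L$ whose mean curvature vector satisfies
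\begin{equation}\label{translator}
H=T^\perp,\qquad T=\partial/\partial x_1 .
\end{equation}
Its entropy is
\[
\Ent(L)=\sup_{P\in\C^2,\ s>0}\ \frac1{4\pi s}\int_L e^{-|F-P|^2/4s}\,d\mu ,
\]
where $F$ is the position vector. The elementary examples are the Lagrangian planes parallel to $T$ and the \emph{grim reaper cylinders}. The latter are products of a grim reaper curve in a complex line with a real line in the orthogonal complex line.

Joyce, Lee and Tsui \cite{JLT} found a further family. The equation
\begin{equation}\label{sigma}
\sigma''+\sigma+\frac1\sigma=0
\end{equation}
has the first integral $\sigma'^2+\sigma^2+2\log\sigma$. A positive solution with maximum $m$ lives on an interval of length $2\int_0^1(1-r^2-2m^{-2}\log r)^{-1/2}dr$, which increases from $0$ to $\pi$ with $m$. So for each $\delta\in(0,\pi)$ there is exactly one positive solution $\sigma$ on $(0,\delta)$ that vanishes at both ends. It is symmetric about $\delta/2$, and
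\begin{equation}\label{sigma-end}
\sigma(\theta)\sim\theta\sqrt{2\log(1/\theta)}\qquad\text{as }\theta\to0.
\end{equation}
The plane curve $w(\theta)=e^{i\theta}(-\sigma'+i\sigma)$ is a self-expander, and the Joyce--Lee--Tsui translator is
\begin{equation}\label{JLT}
\Sigma_\delta=\Big\{\Big(\frac{|w(\theta)|^2-q^2}{2}-i\theta,\ q\,w(\theta)\Big):\ 0<\theta<\delta,\ q\in\R\Big\}.
\end{equation}
It is embedded and simply connected, and its Lagrangian angle is $\theta$. The blow-down of its flow at time $-\infty$ is a pair of planes meeting along a line. Our main result is the following.

\begin{theorem}\label{thm1}
Let $L$ be a connected, properly immersed Lagrangian surface in $\C^2$, without boundary, which satisfies \eqref{translator} and $\Ent(L)<3$. Then $L$ is a plane, a grim reaper cylinder, or, up to a translation and a rotation of the $z_2$-plane, the surface $\Sigma_\delta$ for some $\delta\in(0,\pi)$.
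\end{theorem}

Nothing is assumed about the topology, the curvature or the Lagrangian angle of $L$, and $L$ need not be exact or embedded.

A general smooth blow-up limit is only known to be an ancient flow, with entropy at most the Gaussian density of the singular point. Recall that a Lagrangian flow is \emph{exact} if $\sum(x_jdy_j-y_jdx_j)$ restricts to an exact form, and \emph{almost calibrated} if its Lagrangian angle has oscillation less than $\pi$. A special Lagrangian surface is a complex curve for another orthogonal complex structure of $\R^4$. We call it a \emph{conic} if this curve is a nondegenerate affine conic.

\begin{theorem}\label{thm2}
Let $(M_t)_{t<0}$ be a smooth, connected, properly immersed, exact and almost calibrated Lagrangian mean curvature flow in $\C^2$ with $\sup_t\Ent(M_t)<3$. Then it is one of the following:
\begin{enumerate}
\item[(i)] a static plane;
\item[(ii)] a static special Lagrangian conic;
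\item[(iii)] the flow $\Sigma_\delta+tT$, up to a rigid motion and a parabolic dilation.
\end{enumerate}
In particular, if a blow-down of the flow is a pair of planes meeting along a line, then the flow is a Joyce--Lee--Tsui translator.
\end{theorem}

Entire translating graphs were shown to be flat under bounds on the Hessian of the potential in \cite{CCH,NY}. Neves and Tian \cite{NT} gave conditions under which a Lagrangian translator in $\C^2$ is a plane, and Castro and Lerma \cite{CL} constructed further examples. In Joyce's program \cite{J}, three families of solitons are attached to pairs of planes: Lawlor necks, and the expanders and translators of \cite{JLT}. Uniqueness of the first two was proved by Lotay and Neves \cite{LN} and by Imagi, Joyce and Oliveira dos Santos \cite{IJO}; for recent work on singularities modelled on special Lagrangians, see \cite{SS,Sz}. Lambert, Lotay and Schulze \cite{LLS} treated the ancient flows in Theorem \ref{thm2} whose blow-down is a transverse pair of planes or a double plane. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} proved that in the remaining case the flow is a translator. Which translators occur was left open and, to our knowledge, has remained so. Theorem \ref{thm1} answers this question in $\C^2$. Our method is two-dimensional, and we do not settle the corresponding question in higher dimensions.

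As in \cite{CCY}, the proof is built around the drift equation of the Lagrangian angle $\theta$. Here $\theta$ is not constant, and we use it as a time variable. The translator equation then becomes the Euler system of a one-dimensional gas in a harmonic potential, with density $e^{x_1}$ and pressure $-e^{x_1}$. The surfaces $\Sigma_\delta$ are its Gaussian solutions. A barrier argument shows that the gas begins and ends as a point mass. Its relative entropy with respect to the Gaussian solution is then a convex function on a whole line with sublinear growth, and hence constant. All the identities involved come from Stokes' theorem on $L$, so we never need to know the number of level curves of $\theta$ or the shape of $L$ as $x_1\to-\infty$.

Several tools are borrowed. Euler systems with negative pressure arise in optimal transport and mean field games, where convexity identities in the spirit of McCann \cite{Mc} are well known \cite{GS,P}. Rescaling by a Gaussian solution is used for isothermal fluids in \cite{CarCH}. Separating sheets by their angles goes back to \cite{N}, and our use of the growth of caloric functions follows \cite{CM,LSS}.

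\section{Proof of Theorem \ref{thm1}: the two sheets}\label{sec:sheets}

In Sections \ref{sec:sheets}--\ref{sec:double}, $L$ is as in Theorem \ref{thm1} and is not a plane. We write $x=x_1$ and $z=z_2$, and $A$ denotes the second fundamental form. The entropy bound gives $\mu(L\cap B_r(P))\le Cr^2$ for all $P$ and $r$.

The Lagrangian angle is defined locally by $dz_1\wedge dz_2=e^{i\theta}d\mu$, and $H=J\nabla\theta$. By \eqref{translator}, $\nabla\theta=-\nabla y_1$. Hence $e^{iy_1}dz_1\wedge dz_2$ is a constant multiple of a real area form. So $L$ is orientable, and after a translation $\theta=-y_1$. In an oriented orthonormal frame the matrix of $(dz_1,dz_2)$ is unitary with determinant $e^{i\theta}$. Therefore
\begin{equation}\label{CR}
dz=e^{i\theta}(*dx+i*d\theta),\qquad |\nabla\theta|^2=|H|^2=1-|\nabla x|^2 .
\end{equation}
Define real functions $h,v$ on $L$ by $z=e^{i\theta}(-v+ih)$. Then \eqref{CR} reads
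\begin{equation}\label{structure}
*d\theta=dh-v\,d\theta,\qquad *dx=-dv-h\,d\theta .
\end{equation}
In particular
\begin{equation}\label{jacobian}
d\theta\wedge dh=|H|^2d\mu .
\end{equation}
If $\theta$ were constant, then $h$ would be constant and $L$ would be a plane. Since $L$ is real analytic, $\{H=0\}$ is therefore a closed null set. By \eqref{jacobian}, $h$ is strictly monotone along every regular level curve of $\theta$. So \emph{regular level sets of $\theta$ have no compact components}.

In this section we show that $\theta$ is bounded and that the flow consists, in the distant past, of two nearly flat sheets.

\step{Step 1. Gaussian norms.}
Let $L_t=L+tT$ and $L^\lambda_t=\lambda^{-1}L_{\lambda^2t}$. Functions on $L$ are carried to $L_t$ and $L_t^\lambda$ without changing their values. Given a center $(P,t_0)$, put
\[
s=t_0-t,\qquad Y=F-P,\qquad \Psi=\frac{e^{-|Y|^2/4s}}{4\pi s},\qquad S=H+\frac{Y^\perp}{2s}.
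\]
We write $\Phi$ for the kernel $\Psi$ centered at $(0,0)$. Huisken's monotonicity formula \cite{Hu}, with a weight $f$, is
\begin{equation}\label{mono}
\frac d{dt}\int_{L_t}f\Psi=\int_{L_t}\big((\partial_t-\Delta)f-f|S|^2\big)\Psi ,
\end{equation}
where $\partial_t$ follows the normal motion. Since $|H|\le1$ and the area grows quadratically, it applies to the weights of polynomial growth used below. Taking $f=1$ and using $|H|^2\le2|S|^2+|Y|^2/2s^2$, we get
\begin{equation}\label{Hlocal}
\int_{t_0-s_2}^{t_0-s_1}\!\!\int_{L_t}|H|^2\Psi\le C\Big(1+\log\frac{s_2}{s_1}\Big),\qquad 0<s_1<s_2 .
\end{equation}

Let $\mathcal V$ be the space of restrictions to $L$ of real affine functions of $(y_1,z)$. Its elements solve the heat equation on $L_t$, so
\[
\|g\|_\lambda^2=\int_{L_{-\lambda^2}}g^2\Phi
\]
is nondecreasing in $\lambda$ for $g\in\mathcal V$. Moreover
\begin{equation}\label{pointwise}
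g^2\le Ce^{|F|^2/8\lambda^2}\|g\|^2_{2\lambda}\qquad\text{on }L_t,\quad-\lambda^2\le t\le0 .
\end{equation}
To see this, center $\Psi$ at a point $P$ of $L_t$. As $|g|$ is a subsolution, its value at $P$ is at most $\int|g|\Psi\le\|g\|_{2\lambda}(\int\Psi^2/\Phi)^{1/2}$, with the integrals taken at time $-4\lambda^2$. At that time $\Psi^2/\Phi\le C\lambda^{-2}e^{|P|^2/8\lambda^2}e^{-|F-2P|^2/16\lambda^2}$, which gives \eqref{pointwise}.

Let $\mathcal W\subset\mathcal V$ be a subspace of bounded functions, let $g\in\mathcal V\setminus\mathcal W$, and put
\[
N(\lambda)=\min_{f\in\mathcal W}\|g-f\|_\lambda,\qquad\lambda\ge1 .
\]
Then $N$ is positive and nondecreasing, and $N(\lambda)\le C\lambda$. The minimizer satisfies $\|f\|_1\le\|g\|_1+N(\lambda)\le CN(\lambda)$, so $\sup|f|\le CN(\lambda)$ and
\begin{equation}\label{gN}
\|g\|_\lambda\le CN(\lambda).
\end{equation}
Call a dyadic scale $\lambda=2^k$ \emph{good} if $N(2^j\lambda)\le3^jN(\lambda)$ for all $j\ge0$. There are arbitrarily large good scales, since $3^{-k}N(2^k)\to0$. At a good scale, \eqref{pointwise} and \eqref{gN} give
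\begin{equation}\label{growth}
|g|\le CN(\lambda)\big(1+|F|+\sqrt{|t|}\big)^{\log_23}\qquad\text{on }L_t^\lambda,\quad t\le0 .
\end{equation}
If $\lambda$ is good and $N(\lambda)\le3N(\lambda/2)$, then $\lambda/2$ is good. This has the following consequence.
\begin{itemize}
\item[(G)] If $N(\lambda)/N(\lambda/2)\to r<3$ along the good scales, then every large dyadic scale is good and $N(\lambda)=\lambda^{\log_2r+o(1)}$.
\end{itemize}
For the rest of this section, $g=\theta$ and $\mathcal W$ consists of the constants. If $N$ is bounded, then $\theta$ is bounded by \eqref{pointwise} and \eqref{gN}, and \eqref{mono} with $f=\theta^2$ gives $\int_{-\infty}^{-1}\int_{L_t}|H|^2\Phi<\infty$.

\step{Step 2. The angle omits values.}
By \cite{Hu,Il1,Il2}, every sequence $\lambda\to\infty$ has a subsequence along which $L^\lambda_t$, $t<0$, converges to a self-shrinking integral Brakke flow with Gaussian area less than $3$. By \eqref{Hlocal}, $|T^\perp|=|(JT)^\top|$ tends to zero in $L^2_{loc}$ on the rescaled flows. So $T$ is tangent and $JT$ is normal to the limit. The shrinker equation then shows that the limit is invariant along $T$, and that $\int y_1^2\Phi=2\int|\nabla y_1|^2\Phi=0$ on it at time $-1$. Thus the limit is $\R\times\sqrt{-t}\,\Gamma$, where $\Gamma$ is a self-shrinking integral $1$-varifold in the $z$-plane. By monotonicity, a limit of points of the rescaled flows lies in the support of the limit flow.

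A point $p\in L$ gives the point $\lambda^{-1}(iy_1,z)$ of $L^\lambda_t$ at the time $t=-x(p)/\lambda^2$. So any compact subset of $\C^2\times(-\infty,0)$ only involves, for some $K>1$ and all large $\lambda$, the part
\[
Q_\lambda(K)=\{p\in L:\ \lambda^2/K\le x\le K\lambda^2,\ |y_1|\le K\lambda,\ |z|\le K\lambda\}.
\]

We claim that \emph{for every $K>1$ and every compact interval $I$ of positive length, and for all large $\lambda$ in the subsequence, some $c\in N(\lambda)I$ is not a value of $\theta$ on $Q_\lambda(K)$.}

The set $Q=Q_\lambda(2K)$ has area at most $C\lambda^3$. For $p\in Q$ and $|t+x(p)|\le\lambda$ we have $\Phi(p+tT,t)\ge(C\lambda^2)^{-1}$. Hence
\[
\int_Q|H|^2\le C\lambda\int_{-4K\lambda^2}^{-\lambda^2/4K}\!\!\int_{L_t}|H|^2\Phi=o(\lambda N(\lambda)).
\]
The last equality follows from \eqref{Hlocal} if $N\to\infty$, and from the end of Step 1 if $N$ is bounded. By \eqref{jacobian} and the Cauchy--Schwarz inequality,
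\[
\int_Q|d\theta\wedge dh|=o(\lambda N(\lambda)),\qquad\int_Q|d\theta\wedge dx|=o(\lambda^2N(\lambda)).
\]
Now apply the coarea formula. Outside a subset of $N(\lambda)I$ of relative measure $o(1)$, the value $c$ is regular, and the total variations of $h$ and $x$ on $\{\theta=c\}\cap Q$ are $o(\lambda)$ and $o(\lambda^2)$.

Suppose the claim fails along a subsequence. The lengths of the intervals $N(\lambda)I$ are bounded below. So, after passing to a further subsequence, there is an arc of unit complex numbers $\omega$, each of which is the limit of $e^{ic_\lambda}$ for values $c_\lambda$ as above. The support of $\Gamma$ has locally finite length, so it contains segments in at most countably many directions. Choose $\omega$ to be none of these directions.

A component of $\{\theta=c_\lambda\}$ that meets $Q_\lambda(K)$ is noncompact, so it leaves $Q$. Before it does, $y_1$ is constant, while $x/\lambda^2$ and $h/\lambda$ change by $o(1)$. Hence $z/\lambda$ travels a distance at least $K$, staying within $o(1)$ of a line parallel to $\omega$. In the limit we find a segment parallel to $\omega$ in the support of $\Gamma$. This contradiction proves the claim.

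\step{Step 3. There are two sheets.}
Let $\lambda\to\infty$ through good scales. Along a subsequence, the push-forwards of the measures $\Phi\,d\mu$ on $L^\lambda_{-1}$ under $\theta/N(\lambda)$ converge to a measure $\nu$ on $\R$. By \eqref{growth}, $\min_a\int(b-a)^2d\nu(b)=1$. So the support of $\nu$ has at least two points.

Let $b_1<\dots<b_k$ be points of this support, and choose a compact interval strictly between each consecutive pair. Apply Step 2 to these intervals, with $K\to\infty$ slowly. The omitted values cut $L^\lambda_t$ into $k$ smooth flows, properly immersed in regions that exhaust $\C^2\times(-\infty,0)$. Each subconverges to a nonzero integral Brakke flow. The Gaussian areas of the $k$ limits are nonincreasing in $t$ and have constant sum. So each limit is self-shrinking, and its entropy equals its Gaussian area, which is at least $1$. Hence $k\le2$. The support of $\nu$ thus consists of two points $b_-<b_+$. As in Step 2, the two limits are of the form $\R\times\sqrt{-t}\,\Gamma_\pm$, and each has entropy less than $2$.

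A tangent cone of $\Gamma_\pm$ has density less than $2$, so it is a line or a triple junction. Triple junctions do not occur in limits of smooth flows, which are cyclic mod $2$ \cite{W2}. By Allard's theorem \cite{Al}, $\Gamma_\pm$ is a smooth properly embedded shrinking curve of multiplicity one. By \cite{AL} it is a line or a circle. By White's regularity theorem \cite{W1}, the convergence is smooth. A circle is impossible, because the single-valued function $\theta$ would increase by $2\pi$ along a loop in $L$.

So, on compact subsets of $\C^2\times(-\infty,0)$, the flow $L^\lambda_t$ consists of two \emph{sheets}. Each converges smoothly to a static plane $\R\times e^{i\phi_\pm}\R$. On each sheet $\theta$ is within $o(1)$ of $\phi_\pm+\pi\mathbb Z$, so its oscillation tends to zero, and $\theta/N(\lambda)\to b_\pm$. Together with \eqref{growth}, this gives $N(\lambda)/N(\lambda/2)\to1$. By (G), this description holds along a subsequence of every sequence of dyadic scales, and
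\begin{equation}\label{Nslow}
N(\lambda)\le C\lambda^{1/50}.
\end{equation}
For every center, $\int_{L_t}\Psi$ increases to $2$ as $t\to-\infty$. Thus $\Ent(L)=2$.

\step{Step 4. Sheets that cross are almost static.}
Say that the sheets \emph{cross at scale $\lambda$} if there are points $p_\pm$ on the two sheets of $L_{-\lambda^2}$ that have the same $x_1$ and $z$ coordinates and satisfy $|p_\pm|\le K\lambda$. We show that in this case, for large dyadic $\lambda$,
\begin{equation}\label{crossing}
\int_{-64\lambda^2}^{-2\lambda^2}\!\!\int_{L_t}|H|^2\Phi\le C\lambda^{-1/40},
\end{equation}
where $C$ depends only on $L$ and $K$.

Center $\Psi$ at $(p_-,\lambda-\lambda^2)$. By \eqref{growth}, $\ell=|p_+-p_-|\le CN(\lambda)$. Near $p_\pm$, the sheet is a graph over the disc $|\xi|<\lambda$ of its tangent plane, with height at most $|\xi|^2/\lambda$. Hence
\[
\int_{L_{-\lambda^2}}\Psi\ge\frac2{4\pi\lambda}\int_{|\xi|<\lambda}e^{-(|\xi|+\ell+|\xi|^2/\lambda)^2/4\lambda}d\xi\ge2-CN(\lambda)\lambda^{-1/2}.
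\]
Since $\Ent(L)=2$, \eqref{mono} gives
\begin{equation}\label{defect}
\int_{-\infty}^{-\lambda^2}\!\!\int_{L_t}|S|^2\Psi\le CN(\lambda)\lambda^{-1/2}.
\end{equation}

The tangential divergence of $JY$ vanishes, and $\nabla\Psi=-\Psi Y^\top/2s$. It follows that $\operatorname{div}(\Psi(JY)^\top)=\Psi\,JY\cdot S$. Also
\[
\nabla\theta\cdot JY=-H\cdot Y^\perp=2s(|H|^2-H\cdot S).
\]
Multiplying the divergence identity by $\theta$ and integrating by parts, we obtain
\[
\int_{L_t}|H|^2\Psi\le\int_{L_t}|S|^2\Psi+\frac1s\int_{L_t}|\theta||Y||S|\Psi .
\]
For $-64\lambda^2\le t\le-2\lambda^2$ we have $|t|/2\le s\le|t|$, and $\int\theta^2|Y|^2\Psi\le C\lambda^2N(\lambda)^2$ by \eqref{growth}. So \eqref{defect} and \eqref{Nslow} give
\[
\int_{-64\lambda^2}^{-2\lambda^2}\!\!\int_{L_t}|H|^2\Psi\le CN(\lambda)^{3/2}\lambda^{-1/4}\le C\lambda^{-1/5}.
\]
Let $\widetilde\Phi$ be the kernel centered at $(0,64\lambda^2)$. On this time interval,
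\[
C\lambda^2\Psi\ge e^{-|F|^2/|t|},\qquad C\lambda^2\widetilde\Phi\ge e^{-|F|^2/8|t|},
\]
so $\Phi\le C\Psi^{1/8}\widetilde\Phi^{7/8}$. H\"older's inequality and \eqref{Hlocal} for $\widetilde\Phi$ now yield \eqref{crossing}.

\step{Step 5. The angle is bounded.}
For large dyadic $\lambda$, let $\delta_\lambda$ be the oscillation of $\theta$ on $L^\lambda_{-1}\cap B_1$. By Step 3, $\delta_\lambda$ is comparable to $N(\lambda)$, and $\delta_{2\lambda}-\delta_\lambda\to0$.

Suppose $|\sin\delta_\lambda|\ge1/2$. The slices $\{x_1=0\}$ of the two sheets of $L^\lambda_{-1}$ project to curves in the $z$-plane that are close to two transverse lines. So the sheets cross, with $K=1$. By \eqref{crossing} and interior estimates for the heat equation, the oscillation of $\theta$ on each sheet in $B_5\times[-16,-4]$ is at most $C\lambda^{-1/80}$. Hence
\[
|\delta_{4\lambda}-\delta_{2\lambda}|\le C\lambda^{-1/80}\qquad\text{whenever }|\sin\delta_\lambda|\ge1/2 .
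\]
If $\delta_\lambda\to\infty$, then $\delta_\lambda$ comes within $1/10$ of a point of $\pi/2+\pi\mathbb Z$ at arbitrarily large scales. The bounds above are summable over dyadic scales. So by induction $\delta_\lambda$ stays within $1/2$ of that point forever, a contradiction. Therefore $N$ and $\theta$ are bounded.

Along a subsequence, $\theta$ now converges on the two sheets to constants $\theta_-<\theta_+$. Apply \eqref{mono}, centered at any point of $L$, to a smooth convex function of $\theta$ that is nonnegative and vanishes exactly on $[\theta_-,\theta_+]$. This shows that $\theta_-=\inf\theta$ and $\theta_+=\sup\theta$. So the limit does not depend on the subsequence.

By \eqref{translator}, the operator $\mathcal L=\Delta+\nabla x\cdot\nabla$ satisfies $\mathcal LF=T$, that is,
\begin{equation}\label{drift}
\mathcal L\theta=0,\qquad\mathcal Lz=0,\qquad\mathcal Lx=1 .
\end{equation}
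In particular $\theta$ does not attain its bounds. After rotating $z$ and translating $y_1$, we have proved the following.
\begin{itemize}
\item[(S)] There is $\delta>0$ such that $0<\theta<\delta$ on $L$. As $\lambda\to\infty$, the flow $L^\lambda_t$ consists, on compact subsets of $\C^2\times(-\infty,0)$, of two sheets. They converge smoothly to $\R\times\R$ and $\R\times e^{i\delta}\R$, and $\theta$ converges on them to $0$ and $\delta$.
\end{itemize}

\section{Proof of Theorem \ref{thm1}: distinct planes}\label{sec:distinct}

We now assume that $\delta\notin\pi\mathbb Z$, and prove that $\delta<\pi$ and that $L$ is a translate of $\Sigma_\delta$.

\step{Step 1. A barrier for the angle.}
We first show that
\begin{equation}\label{outer}
|A|\to0\quad\text{and}\quad\min\{\theta,\delta-\theta\}\to0\qquad\text{as }|F|\to\infty\text{ in }\{x+|z|\ge0\}.
\end{equation}
Take a divergent sequence $p_j$ in this region and put $\lambda_j^2=|x(p_j)|+|z(p_j)|^2$. The corresponding points of the flows $L^{\lambda_j}_t$ have times $t_j=-x(p_j)/\lambda_j^2$. They subconverge to a point $(0,\zeta)$ at a time $t_\infty\le0$, where $|t_\infty|+|\zeta|^2=1$. If $t_\infty<0$, then (S) applies.

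If $t_\infty=0$, then $(0,\zeta)$ lies on at most one of the two planes. Given $\epsilon>0$, choose $r$ small. For centers near $((0,\zeta),0)$ and large $j$, the integral of $\Psi$ over $L^{\lambda_j}_{-r^2}$ is less than $1+\epsilon$. By monotonicity and \cite{W1}, the curvature of the rescaled flows and its derivatives are uniformly bounded in a space-time neighborhood of this point. Thus $|A|(p_j)\le C/\lambda_j$. Following the normal motion from time $t_j$ back to a small time $-s<0$ changes $\theta$ by at most $C(s+|t_j|)$. At time $-s$ we can apply (S). Letting $s\to0$ proves \eqref{outer}.

Choose $R>0$ so large that on $\{x+|z|\ge R\}$ we have $|A|\le1$, $|H|\le1/4$ and $\theta\notin[\delta/3,2\delta/3]$. Let $U$ be the part of this set where $\theta<\delta/3$. We claim that
\begin{equation}\label{barrier}
\theta\le\delta\,e^{(R-x-|z|)/3}\qquad\text{on }U .
\end{equation}
This holds on $\partial U$, and $\theta\to0$ at infinity in $U$. If it fails, then $\theta-\delta e^{(R-x-|z|)/3}$ has a positive interior maximum. Choose $|\omega|=1$ with $\operatorname{Re}(\bar\omega z)=|z|$ at that point, and put $f=(x+\operatorname{Re}(\bar\omega z)-R)/3$. Then $\theta-\delta e^{-f}$ has a local maximum there as well. This is impossible, because $\mathcal L\theta=0$ and
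\[
\mathcal Le^{-f}=e^{-f}\big(|\nabla f|^2-\mathcal Lf\big)\le e^{-f}\big(\tfrac29-\tfrac13\big)<0 .
\]

After increasing $R$, interior gradient estimates for $\mathcal L\theta=0$ and \eqref{structure} give
\begin{equation}\label{decay}
|H|\le Ce^{-(x+|z|)/3},\qquad|\nabla h|\le C(1+|z|)e^{-(x+|z|)/3}\qquad\text{on }U .
\end{equation}
Consider a flow line of $\nabla x=T-H$ starting in $U$. It satisfies $x'\ge15/16$ and $|z'|\le|H|\le1/4$, so it stays in $U$. By \eqref{decay}, $z$ remains bounded along it and $h$ has a limit. At the height $x=\lambda^2$, any two such lines lie on the first sheet in (S), so they are joined by a path of bounded length. Thus the limit of $h$ is the same number $a$ for all of them. Integrating \eqref{decay} along the flow lines, we get
\begin{equation}\label{hlimit}
|h-a|\le C(1+|z|)e^{-(x+|z|)/3}\qquad\text{on }U .
\end{equation}
The same argument applies where $\theta$ is close to $\delta$, with another constant in place of $a$.

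\step{Step 2. The Euler system.}
On $\{H\ne0\}$ the functions $(\theta,h)$ are local coordinates, by \eqref{jacobian}. Write $\dot f=f_\theta+vf_h$, so that
\begin{equation}\label{wedge}
df\wedge dg=(\dot fg_h-f_h\dot g)\,d\theta\wedge dh .
\end{equation}
Substitute \eqref{structure} into the identities $dx\wedge*d\theta=d\theta\wedge*dx$ and $dx\wedge d\theta=*dx\wedge*d\theta$. The result is
\begin{equation}\label{euler}
\dot h=v,\qquad\dot x=-v_h,\qquad\dot v=x_h-h .
\end{equation}
The form
\[
\eta=e^x*d\theta=e^x(dh-v\,d\theta)
\]
is smooth on $L$ and closed. Orient the regular level curves of $\theta$ by $dh>0$, and put
\[
\av f(c)=\int_{\{\theta=c\}}f\,\eta=\int_{\{\theta=c\}}fe^x\,dh .
\]

By \eqref{outer}, for $0<c_1<c_2<\delta$ the function $x+|z|$ is bounded above on $\{c_1\le\theta\le c_2\}$. So $e^x\le Ce^{-(|x|+|z|)/2}$ there. Let $\beta$ be a smooth $1$-form on $L$ such that, on each of these sets, $|\beta|+|d\beta|$ is bounded by $e^x$ times a polynomial in $|F|$. Stokes' theorem gives $\int_Ld(\varphi(\theta)\beta)=0$ for $\varphi\in C_c^\infty(0,\delta)$. By the coarea formula, $\int_{\{\theta=c\}}\beta$ agrees almost everywhere with a locally absolutely continuous function of $c$, with which we identify it. Since $\{H=0\}$ is a null set,
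\begin{equation}\label{stokes}
\frac d{dc}\int_{\{\theta=c\}}\beta=\av f\qquad\text{if }d\beta=f\,d\theta\wedge\eta\text{ on }\{H\ne0\}.
\end{equation}
The same argument shows that $\int_{\{\theta=c\}}d(fe^x)=0$ when $f$ is a polynomial in $(x,h,v)$ with coefficients smooth in $\theta\in(0,\delta)$. For such $f$ we thus have the two rules
\begin{equation}\label{rules}
\av f'=\av{\dot f},\qquad\av{f_h+fx_h}=0 .
\end{equation}

By \eqref{euler} and \eqref{rules}, $\av1$ is a positive constant, $\av h'=\av v$ and $\av v'=-\av h$. The last two identities say that $\av z$ is constant. Translations in $x$ and $z$ preserve (S), so we may assume from the start that
\[
\av1=1,\qquad\av h=\av v=0 .
\]

We next bound $\delta$. Let $E=\av x$. Then $E'=-\av{v_h}$ is the integral of $\beta=-e^xdv$ over the level set. By \eqref{wedge} and \eqref{euler},
\[
d\beta=(v_h^2+x_h^2-hx_h)\,d\theta\wedge\eta .
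\]
Since $\av{hx_h}=-1$, we get $E''\ge\av{v_h^2}+1\ge E'^2+1$. Thus $(\arctan E')'\ge1$ on $(0,\delta)$, so $\delta\le\pi$. By our assumption, $\delta<\pi$. From now on $\sigma$ is the solution of \eqref{sigma} on $(0,\delta)$ that vanishes at both ends.

\step{Step 3. The variance.}
Put $V=\av{h^2}$. By \eqref{euler} and \eqref{rules},
\begin{equation}\label{virial}
V'=2\av{hv},\qquad V''=2\av{v^2}-2V-2 .
\end{equation}
Also $\av{\frac12v^2+\frac12h^2-x}'=\av{v_h+vx_h}=0$, and hence
\begin{equation}\label{energy}
E=\tfrac14V''+V+\text{const}.
\end{equation}
We claim that
\begin{equation}\label{variance}
V\le\sigma^2 .
\end{equation}

We first show that $\liminf_{c\to0}V(c)=0$. Let
\[
\varphi=(1+|z|)\min\{1,(1-x-|z|/2)_+\}.
\]
On its support $e^x$ decays exponentially in $|F|$. Testing $\operatorname{div}(e^x\nabla\theta)=0$ with $\varphi^2/\theta$, first with an extra cutoff, gives
\[
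\int_0^\delta\frac{\av{\varphi^2}(c)}{c^2}\,dc=\int_L\varphi^2\frac{|\nabla\theta|^2}{\theta^2}e^x\,d\mu\le4\int_L|\nabla\varphi|^2e^x\,d\mu<\infty .
\]
So $\av{\varphi^2}(c_j)\to0$ along a sequence $c_j\to0$, which can be chosen outside any given null set. Where $x\le-|z|/2$ we have $(h-a)^2\le C\varphi^2$. Where $x\ge-|z|/2$ we have $x+|z|\ge(|x|+|z|)/3$. The sets $\{\theta=c_j\}$ leave every compact set, so on their second part $h\to a$ uniformly, by \eqref{hlimit}. As $\av h=0$,
\[
V(c_j)\le\av{(h-a)^2}(c_j)\to0 .
\]
In the same way, $\liminf_{c\to\delta}V(c)=0$.

Let $u=\sqrt V$. Where $u>0$, the Cauchy--Schwarz inequality gives $u'^2\le\av{v^2}$, so \eqref{virial} gives
\[
u''+u+\frac1u\ge0 .
\]
Since $\delta<\pi$, the function $\chi(\theta)=\cos(\theta-\delta/2)$ is positive on $[0,\delta]$. Wherever $k=(u-\sigma)/\chi$ is positive,
\[
(\chi^2k')'=\chi\big((u-\sigma)''+u-\sigma\big)\ge\chi\Big(\frac1\sigma-\frac1u\Big)>0 .
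\]
So $k$ has no positive local maximum. Since $\liminf k\le0$ at both ends, $k\le0$. This proves \eqref{variance}.

\step{Step 4. The relative entropy.}
Define smooth functions on $L$ by
\[
G=\sigma v-\sigma'h,\qquad X=x+\frac{h^2}{2\sigma^2}+\log\sigma .
\]
By \eqref{sigma} and \eqref{euler},
\begin{equation}\label{GX}
\dot G=\sigma X_h,\qquad\sigma^2\dot X=\frac{hG}\sigma-\sigma G_h .
\end{equation}
Hence $\sigma^2\av X'$ is the integral over the level set of the smooth form
\[
\beta=\frac{hG}\sigma\,\eta-\sigma e^x\,dG .
\]
To compute $d\beta$, note that
\[
\Big(\frac{hG}\sigma\Big)^{\textstyle\cdot}=\frac{G^2}{\sigma^2}+hX_h,\qquad
(x+\log\sigma)^{\textstyle\cdot}=-\frac{G_h}\sigma,\qquad
x_h=X_h-\frac h{\sigma^2}.
\]
By \eqref{wedge} and \eqref{GX}, the last two identities give
\[
-d(\sigma e^x)\wedge dG=(G_h^2+\sigma^2X_h^2-hX_h)\,d\theta\wedge\eta .
\]
The terms $hX_h$ cancel in $d\beta$, and \eqref{stokes} yields
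\begin{equation}\label{convex}
\big(\sigma^2\av X'\big)'=\Big\langle\sigma^2X_h^2+G_h^2+\frac{G^2}{\sigma^2}\Big\rangle\ge0 .
\end{equation}
Thus $\av X$ is a convex function of
\[
\tau=\int_{\delta/2}^\theta\sigma^{-2}.
\]
By \eqref{sigma-end}, $|\tau|\sim(2\theta\log(1/\theta))^{-1}$ as $\theta\to0$, and similarly as $\theta\to\delta$. In particular $\tau$ ranges over all of $\R$.

By \eqref{energy} and \eqref{variance}, $\av X\le\frac14V''+C$. Average this inequality against a smooth bump function of integral one supported in $(\epsilon,2\epsilon)$, and integrate by parts twice. By \eqref{variance} and \eqref{sigma-end}, there is a point of $(\epsilon,2\epsilon)$ at which
\[
\av X\le C+C\epsilon^{-2}\sup_{(\epsilon,2\epsilon)}\sigma^2\le C\log(1/\epsilon).
\]
The same holds near $\delta$. So $\liminf\av X/|\tau|\le0$ as $\tau\to-\infty$ and as $\tau\to+\infty$. A convex function on $\R$ with this property is constant.

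Therefore the right side of \eqref{convex} vanishes, and $G=X_h=0$ on $\{H\ne0\}$. By \eqref{GX}, also $\dot X=0$ there. So on all of $L$ we have $G=0$, and $X$ is constant. With $q=h/\sigma$, this says that
\[
z=q\,w(\theta),\qquad x=-\frac{q^2}2-\log\sigma+\text{const}=\frac{|w(\theta)|^2-q^2}2+\text{const},
\]
where we used the first integral of \eqref{sigma}. After a translation in $x$, the immersion is thus a proper local diffeomorphism from $L$ to $\Sigma_\delta$. Since $\Sigma_\delta$ is simply connected, it is a diffeomorphism.

\section{Proof of Theorem \ref{thm1}: a double plane}\label{sec:double}

It remains to treat $\delta\in\pi\mathbb Z$. Then both sheets in (S) converge to $\R^2=\{y_1=y_2=0\}$. We show that
\begin{equation}\label{hyperplane}
y_2\in\mathcal W:=\operatorname{span}\{1,\theta\}.
\end{equation}
Suppose not. Apply Step 1 of Section \ref{sec:sheets} to $g=y_2$ and this $\mathcal W$, and write $D(\lambda)=\min_{f\in\mathcal W}\|y_2-f\|_\lambda$ in place of $N(\lambda)$.

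Let $(\xi_1,\xi_2)$ be the coordinates of $\R^2$, over which the sheets of $L^\lambda_t$ are graphs. Along a sequence of good scales, $y_2/D(\lambda)$ subconverges smoothly on the two sheets to ancient solutions $f_\pm$ of the heat equation. By \eqref{growth} they grow less than quadratically, so they are affine in $\xi$ and independent of $t$. A function on $L$, viewed on a sheet, is annihilated by $\lambda\partial_{\xi_1}+\partial_t$. So the limits do not depend on $\xi_1$, and
\[
f_\pm=c_\pm\xi_2+d_\pm ,
\]
with coefficients bounded independently of the sequence. The space $\mathcal W$ converges to the space of pairs of constants. Hence, by \eqref{growth},
\[
\frac{D(s\lambda)^2}{D(\lambda)^2}\to2s^2(c_-^2+c_+^2)\qquad\text{for each }s>0 .
\]
Taking $s=1$ and $s=1/2$, we find $c_-^2+c_+^2=1/2$ and $D(\lambda)/D(\lambda/2)\to2$. By (G), all large dyadic scales are good and
\begin{equation}\label{Dgrowth}
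D(\lambda)=\lambda^{1+o(1)}.
\end{equation}

By \eqref{CR}, the slope $\partial y_2/\partial x_2$ of a sheet equals $\tan(\theta+O(|H|))$. On compact subsets of the rescaled flow this slope tends to zero, and the unscaled mean curvature satisfies $|H|\le C/\lambda=o(D(\lambda)/\lambda)$. Therefore
\[
\frac{\lambda\,\theta}{D(\lambda)}\to c_-\ \text{ on the first sheet},\qquad
\frac{\lambda(\theta-\delta)}{D(\lambda)}\to c_+\ \text{ on the second}.
\]
Since $0<\theta<\delta$, we have $c_-\ge0\ge c_+$, and so $c_--c_+\ge1/\sqrt2$. This holds for every subsequential limit, and it has two consequences for all large dyadic $\lambda$. First,
\begin{equation}\label{mlower}
m(\lambda):=\int_{L_{-\lambda^2}}\theta(\delta-\theta)\Phi\ge\frac{D(\lambda)}{C\lambda}.
\end{equation}
Second, $f_--f_+$ changes sign on a fixed bounded interval. So the sheets cross at scale $\lambda$, with a constant $K$ independent of $\lambda$.

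Now $(\partial_t-\Delta)\big(\theta(\delta-\theta)\big)=2|H|^2$, and $m(\lambda)\to0$ as $\lambda\to\infty$. Using \eqref{mono} and summing \eqref{crossing} over dyadic scales, we get
\[
m(\lambda)\le2\int_{-\infty}^{-\lambda^2}\!\!\int_{L_t}|H|^2\Phi\le C\lambda^{-1/40}.
\]
This contradicts \eqref{Dgrowth} and \eqref{mlower}, and proves \eqref{hyperplane}.

So $L$ lies in a real hyperplane $\{y_2+by_1=a\}$. If $n$ is its unit normal, then the constant vector $Jn$ is tangent to the Lagrangian $L$ everywhere. As $L$ is complete, it is the product of the line $\R Jn$ with a complete curve in the orthogonal complex line. By \eqref{translator}, this curve is a translating solution of the curve shortening flow. It is not straight, so it is a grim reaper. Theorem \ref{thm1} is proved.

\section{Proof of Theorem \ref{thm2}}

We use the following theorem of Lotay, Schulze and Sz\'ekelyhidi \cite{LSS}: an exact, almost calibrated ancient Lagrangian mean curvature flow in $\C^2$ with entropy less than three is special Lagrangian, a union of planes, or a translator.

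As our flow is connected, it is either a static special Lagrangian or a non-planar translator with nonzero velocity. In the first case its image is, for another orthogonal complex structure, an irreducible closed complex curve with quadratic area growth. By Stoll's theorem \cite{St} the curve is algebraic, and its degree is its density at infinity. This is at most the entropy, so the curve is a line or a nondegenerate conic. The immersion is a covering of this smooth curve. It has one sheet, by simple connectivity for a line and by the entropy bound for a conic. This gives (i) or (ii).

In the second case we normalize the velocity to be $T$ and apply Theorem \ref{thm1}. The Lagrangian angle of a grim reaper cylinder has oscillation exactly $\pi$, so it is excluded, and we obtain (iii).

Finally, two distinct Lagrangian planes in $\C^2$ that meet along a line have different angles mod $\pi$. They cannot form the blow-down of a special Lagrangian, so a flow with this blow-down is of type (iii). Theorem \ref{thm2} is proved.

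\end{document}
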